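\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\an}{\mathrm{an}}
\newcommand{\hyb}{\mathrm{hyb}}
\newcommand{\MA}{\mathrm{MA}_{\mathrm{NA}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}

\title{Hybrid dynamics of cohomologically hyperbolic automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider meromorphically degenerating families $\{f_t\}_{t\in\bD^*}$ of automorphisms of projective manifolds of any dimension. Assuming only that one dynamical degree is larger than all the others, we show that $f_t$ has a unique measure of maximal entropy, and that this measure converges in the hybrid space to an exponentially mixing measure on the Berkovich space. This extends a theorem of Irokawa on K3 surfaces. For surfaces, threefolds and hyperk\"ahler manifolds, we also show that the sum of the positive Lyapunov exponents, divided by $\log|t|^{-1}$, converges to its non-archimedean counterpart. For K3 surfaces this was predicted by Filip.
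\end{abstract}
\maketitle

\section{Introduction}

This paper is about the limits of measures of maximal entropy, and of their Lyapunov exponents, in degenerating families of automorphisms. We begin with the setting and the results. Precise definitions are in Sections \ref{sec:setup} and \ref{sec:model}.

An automorphism of a compact K\"ahler manifold of dimension $k\geq2$ has dynamical degrees $d_0,\dots,d_k$. It is \emph{cohomologically hyperbolic} if one of them, $d_p$, is strictly larger than the others. On a surface or a hyperk\"ahler manifold this just means that the entropy is positive \cite{Can,Og}.

Let $X\to\bD^*$ be a family of projective manifolds with a fiberwise automorphism $f$, both meromorphic at the origin. The hybrid space $X^{\hyb}$ of Berkovich and Boucksom--Jonsson \cite{BJ,Fa} completes the family by putting the Berkovich space $X^{\an}$ of $X_{\bC((t))}$ over $t=0$. For hyperbolic automorphisms of K3 surfaces, Irokawa \cite{Ir} proved that Cantat's measures \cite{Can} converge in $X^{\hyb}$ to the measure constructed by Filip \cite{Fi}. Our main theorem holds for arbitrary fibers.

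\begin{thm}[Theorem \ref{thm:main}]\label{thm:A}
Suppose that $f_t$ is cohomologically hyperbolic. Then it has a unique probability measure of maximal entropy $\eta_t$, and there is an $f$-invariant probability measure $\eta_0$ on $X^{\an}$ such that
\[
\lim_{t\to0}\eta_t=\eta_0\quad\text{weakly on }X^{\hyb}.
\]
The measure $\eta_0$ is a limit of explicit mixed Monge-Amp\`ere measures. It gives no mass to proper algebraic subvarieties, and it is mixing, at an exponential rate on model functions.
\end{thm}

The hypothesis cannot be weakened to positive entropy. For $f\times\mathrm{id}_{\bP^1}$, the measures $\eta_t\otimes\delta_{z(t)}$ have maximal entropy for every choice of points $z(t)$, and they need not converge.

Filip \cite[\S1.1]{Fi} also predicted that, on K3 surfaces, the Lyapunov exponent of $\eta_t$ grows like $\log|t|^{-1}$ times that of $\eta_0$. Convergence of the measures gives only the upper bound, since the exponent is an infimum of integrals. We prove the lower bound as well. Let $\chi_1(t)\geq\dots\geq\chi_k(t)$ be the exponents of $\eta_t$, of which exactly $p$ are positive. Let $\lambda_1\geq\dots\geq\lambda_k$ be those of $\eta_0$, for the $t$-adic absolute value with $|t|=e^{-1}$.

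\begin{thm}\label{thm:B}
In the situation of Theorem \ref{thm:A}, we have $\lambda_p\geq0\geq\lambda_{p+1}$. Moreover,
\begin{equation}\label{eq:lyap}
\lim_{t\to0}\frac{\sum_{j\leq p}\chi_j(t)}{\log|t|^{-1}}=\sum_{j\leq p}\lambda_j
\qquad\text{and}\qquad
\lim_{t\to0}\frac{\sum_{j>p}\chi_j(t)}{\log|t|^{-1}}=\sum_{j>p}\lambda_j
\end{equation}
in each of the following cases:
\begin{enumerate}
\item $p=1$ or $p=k-1$, which is automatic for surfaces and threefolds;
\item $X$ carries a relative holomorphic symplectic form, meromorphic at $t=0$, that each $f_t$ preserves up to a scalar, which is automatic for hyperk\"ahler fibers;
\item the exponents of $\eta_0$ do not satisfy $\lambda_1>0=\lambda_p=\lambda_{p+1}>\lambda_k$.
\end{enumerate}
\end{thm}

In particular, $\chi_j(t)=\lambda_j\log|t|^{-1}+o(\log|t|^{-1})$ for $j=1,2$ in every meromorphic family of surface automorphisms of positive entropy. We do not know whether \eqref{eq:lyap} holds outside these three cases. There we prove only that the upper limit of the first quotient is at most $\sum_{j\leq p}\lambda_j$.

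The theory of Dinh--Sibony \cite{DS} and De Th\'elin--Dinh \cite{DD} gives a unique measure of maximal entropy under an extra assumption, called \emph{simple action on cohomology}: on $H^{p,p}$, the eigenvalue $d_p$ should be simple and strictly dominant. The next theorem shows that this assumption is automatic.

\begin{thm}\label{thm:C}
Let $f$ be an automorphism of a connected compact K\"ahler manifold of dimension $k$. Let $1\leq p\leq k-1$ satisfy $d_p^2>d_{p-1}d_{p+1}$. Then $d_p$ is an algebraically simple eigenvalue of $f^*$ on $H^{p,p}$, and every other eigenvalue $\rho$ on this space satisfies
\[
|\rho|\leq d_p\left(\frac{d_{p-1}d_{p+1}}{d_p^2}\right)^{1/(2\nu)},\qquad \nu=\binom kp .
\]
\end{thm}

Theorems \ref{thm:A} and \ref{thm:B} are modeled on Favre's results \cite{Fa} for endomorphisms of $\bP^k$, which followed work of DeMarco and Faber \cite{DF} on $\bP^1$. Related convergence theorems concern H\'enon maps \cite{IrH}, sequences of rational maps \cite{FG} and continuous semipositive hybrid metrics \cite{PS}. These works, like \cite{Ir}, use potentials of $(1,1)$-currents. Our Green currents need not be products of such currents, and we replace the potentials by solutions of a $dd^c$-equation in higher bidegree that have size $O(\log|t|^{-1})$. Favre also found the asymptotics of the sum of all exponents, which is the integral of a single function. Analogues of \eqref{eq:lyap} for a top exponent are due to Dujardin and Favre \cite{DuF} for random products in $\mathrm{SL}(2,\bC)$, and Dujardin \cite{Du} proved continuity of the exponents of H\'enon maps.

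For $p=1$, simplicity in Theorem \ref{thm:C} is due to Truong \cite{Tr}; see also \cite{DaF}. For general $p$, Hu and Jiang \cite{HJ} and Hu \cite{Hu} recently showed that the inequality $d_p^2>d_{p-1}d_{p+1}$ forces purely exponential degree growth. Luo and Zhou \cite{LZ} deduced a finiteness theorem for ergodic measures of maximal entropy. We have not found the simplicity statement for general $p$ in the literature.

\subsection*{Organization of this paper}
Sections \ref{sec:setup} and \ref{sec:model} fix the setting and collect background. Theorem \ref{thm:C} is proved in Section \ref{sec:simple}. Section \ref{sec:pot} constructs the potentials, and uses no hyperbolicity. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:hybrid} and \ref{sec:lyap}.

\section{General setup and the dynamics over complex and non-archimedean varieties}\label{sec:setup}

\subsection{Automorphisms of compact K\"ahler manifolds}
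Let $f$ be an automorphism of a connected compact K\"ahler manifold of dimension $k$ with K\"ahler form $\omega$. We write $\omega_n=(f^n)^*\omega$ for $n\in\bZ$, and $dd^c=\frac i\pi\partial\bar\partial$. The dynamical degree
\[
d_j=\lim_{n\to\infty}\Big(\int\omega_n^j\wedge\omega^{k-j}\Big)^{1/n}
\]
is the spectral radius of $f^*$ on $H^{j,j}$, and is itself an eigenvalue. The sequence $(\log d_j)_j$ is concave.

Suppose that $d:=d_p>d_j$ for all $j\neq p$. Since $d_0=d_k=1$, both $p$ and $q:=k-p$ are positive.

\begin{prop}[\cite{Di}, {\cite[\S4]{DS}}, {\cite[Theorem 1.2]{DD}}]\label{prop:DS}
Assume that $d$ is a simple eigenvalue of $f^*$ on $H^{p,p}$ and that the other eigenvalues on this space have smaller modulus.
\begin{enumerate}
\item The same is true on the whole cohomology.
\item The forms $d^{-n}\omega_n^p$ and $d^{-n}\omega_{-n}^q$ converge to non-zero positive closed currents $T_+$ and $T_-$ as $n\to\infty$. The measures $T_+\wedge d^{-n}\omega_{-n}^q$ converge to a measure $T_+\wedge T_-$ of mass $c>0$.
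\item The measure $\eta=c^{-1}T_+\wedge T_-$ is the unique invariant probability measure of maximal entropy. It is mixing and has $p$ positive and $q$ negative Lyapunov exponents, counted with complex multiplicity.
\end{enumerate}
\end{prop}

Replacing $f$ by $f^{-1}$ exchanges $p$ and $q$, and does not change $d$ or $\eta$.

\subsection{Non-archimedean and hybrid analytification}
Let $K\subset\bC((t))$ be the field of germs of meromorphic functions at $0$. A \emph{meromorphic family} is a smooth, geometrically connected projective variety $X\subset\bP^N_K$ of dimension $k\geq 2$, with an automorphism $f$ over $K$. For small $r$ it defines a holomorphic family $(X_t,f_t)$ over $0<|t|\leq r$. We shrink $r$ freely, and we put
\[
\ell=\log|t|^{-1}\geq1 .
\]
We normalize the $t$-adic absolute value by $|t|=e^{-1}$, and write $X^{\an}$ for the Berkovich analytification of $X_{\bC((t))}$.

We use the following properties of the hybrid space \cite[Theorem 1.2]{Fa}. It is a compact Hausdorff space $X^{\hyb}$ with a continuous map to $\bar\bD_r$. The fiber over $t\neq0$ is $X_t$, and the fiber over $0$ is $X^{\an}$. If $g$ is a regular function on a Zariski open set $U$, then $|g|^{1/\ell}$ on the sets $U_t$ and $|g|$ on $U^{\an}$ together form a continuous function. Measures on the fibers are regarded as measures on $X^{\hyb}$.

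\section{Model functions and Monge-Amp\`ere measures}\label{sec:model}

\subsection{Notations}
In a meromorphic family, $\omega$ is the Fubini-Study form on $X_t$, and norms refer to $\omega$ unless we say otherwise. We often omit the index $t$. The letter $C$ denotes constants that do not depend on $t$ or on numbers of iterates. Positivity of forms means strong positivity.

After cutting the punctured disc along a ray, we identify all the algebras $H^*(X_t,\bR)$ with one algebra $H$ by parallel transport, and we fix a norm on $H$. The operator $f^*$ and the Chern classes of line bundles on $X$ are then independent of $t$. So are the dynamical degrees. The class of a closed form $\Omega$ is written $\{\Omega\}$.

\subsection{Model functions}
Let $\tau=(\tau_a)$ be a finite family of sections generating a line bundle on $X$, and put $\|\tau\|^2=\sum|\tau_a|^2$ in a local trivialization. We call $\theta_\tau=dd^c\log\|\tau\|$ a \emph{model form}, and a \emph{K\"ahler model form} if $\tau$ defines an embedding. Each $\omega_n$ is a K\"ahler model form. We have
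\begin{equation}\label{eq:FS}
\theta_\tau=\frac{i}{2\pi\|\tau\|^4}\sum_{a<b}\xi_{ab}\wedge\bar\xi_{ab},\qquad \xi_{ab}=\tau_a\,d\tau_b-\tau_b\,d\tau_a .
\end{equation}
Two generating families $\tau,\tau'$ of the same line bundle define a \emph{model function}
\[
\Phi=\frac1\ell\log\frac{\|\tau\|}{\|\tau'\|}\ \text{ on }X_t,\qquad
\Phi=\log\frac{\max|\tau_a|}{\max|\tau'_a|}\ \text{ on }X^{\an}.
\]
It is continuous on $X^{\hyb}$, hence bounded, and $\Phi\circ f$ is again a model function. These are fiberwise smooth versions of the functions in \cite{Fa}.

The real multiples of model functions are dense in $C^0(X^{\an})$ \cite[Theorem 2.12]{Fa}. By compactness, a continuous function on $X^{\hyb}$ that is small on $X^{\an}$ is small on the nearby fibers. Thus, for positive measures of bounded mass, weak convergence as $t\to0$ can be tested on model functions.

\begin{lmm}\label{lmm:model}
\begin{enumerate}
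\item If $V$ and $V'$ are wedge products of $k$ K\"ahler model forms, then $\frac1{2\ell}\log(V/V')$ is a model function.
\item Every model form $\theta$ satisfies $\theta\leq e^{C\ell}\omega$. In particular $\|Df^{\pm1}\|\leq e^{C\ell}$.
\item For every model function $\Phi$ there are smooth closed $(1,1)$-forms $\Theta_\Phi$ on the $X_t$ with
\[
\pm dd^c\Phi\leq\Theta_\Phi,\qquad d\Phi\wedge d^c\Phi\leq\Theta_\Phi\leq e^{C\ell}\omega,\qquad\|\{\Theta_\Phi\}\|\leq C/\ell .
\]
\end{enumerate}
\end{lmm}

\begin{proof}
For an embedding, the $\xi_{ab}$ generate a twist of the cotangent bundle. So \eqref{eq:FS} writes $V/V'$ as a quotient of two sums of squares of generating sections of one line bundle. This gives (1). Applying (1) to $(\theta+\omega)\wedge\omega^{k-1}$ and $\omega^k$ gives (2).

For (3), take $B\geq1+\sup|\Phi|$ and put
\[
\Theta_\Phi=\tfrac12dd^c(\Phi^2)+\tfrac B\ell(\theta_\tau+\theta_{\tau'})
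=d\Phi\wedge d^c\Phi+\tfrac\Phi\ell(\theta_\tau-\theta_{\tau'})+\tfrac B\ell(\theta_\tau+\theta_{\tau'}).
\]
Only the pointwise upper bound needs an argument. On the projective space with coordinates $(\tau,\tau')$, the function $u=\log(\|\tau\|/\|\tau'\|)$ satisfies $|du|\leq C\cosh u$. On the image of $X_t$ we have $|u|\leq C\ell$, and we conclude by (2).
\end{proof}

\subsection{Monge-Amp\`ere measures}
Let $\theta_1,\dots,\theta_k$ be K\"ahler model forms. Choose an snc model of $X$ on which the corresponding embeddings extend to morphisms. Let $\mathcal L_j$ be the pull-backs of $\mathcal O(1)$, and let $\sum b_EE$ be the central fiber. The mixed non-archimedean Monge-Amp\`ere measure is
\[
\MA(\theta_1,\dots,\theta_k)=\sum_Eb_E\,(\mathcal L_1\cdots\mathcal L_k\cdot E)\,\delta_{x_E},
\]
where $x_E\in X^{\an}$ is the divisorial point of $E$.

\begin{prop}[{\cite[\S3]{Fa}}, {\cite[Proposition 4.1]{Ir}}]\label{prop:MA}
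As $t\to0$, the measures $\theta_1\wedge\dots\wedge\theta_k$ on $X_t$ converge weakly on $X^{\hyb}$ to $\MA(\theta_1,\dots,\theta_k)$.
\end{prop}

\section{Simplicity of the action on cohomology}\label{sec:simple}

In this section $f$ is a single automorphism of a connected compact K\"ahler manifold. Fix $n\geq1$ and consider the K\"ahler forms
\[
\kappa_s=\omega+e^s\omega_n,\qquad s\in\bR .
\]
For a complex class $a\in H^{p,p}$, let $\|a\|_s$ be the $L^2$ norm of its harmonic representative for $\kappa_s$. This is the least $L^2$ norm of a closed form in $a$. It depends smoothly on $s$ for $a\neq0$, because the spaces of harmonic forms have constant dimension. The next lemma says that $\|a\|_s^2$ cannot decay faster than $e^{-ps}$, and that two independent directions cannot both attain this rate.

\begin{lmm}\label{lmm:gram}
Let $G(s)$ be the Gram determinant, for $\|\cdot\|_s$, of two linearly independent classes in $H^{p,p}$. Then $(\log G)'\geq-2p+1/\nu$, where $\nu=\binom kp$.
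\end{lmm}

\begin{proof}
Fix $s$, and let $\beta$ be the $\kappa_s$-harmonic representative of a class $a$. We have $\|a\|_{s'}^2\leq\|\beta\|^2_{L^2(\kappa_{s'})}$ for all $s'$, with equality at $s'=s$. Hence both sides have the same derivative at $s$.

At a given point, choose a coframe in which $\kappa_s=i\sum e_j\wedge\bar e_j$ and $e^s\omega_n=i\sum\mu_je_j\wedge\bar e_j$, with $1\geq\mu_1\geq\dots\geq\mu_k\geq0$. Write $\beta=\sum\beta_{IJ}\,e_I\wedge\bar e_J$. The logarithmic derivative at $s'=s$ of $|e_I\wedge\bar e_J|^2_{\kappa_{s'}}\kappa_{s'}^k$ is
\[
b_{IJ}=\sum_{j\notin I\cup J}\mu_j-\sum_{j\in I\cap J}\mu_j\geq-p .
\]
Therefore $\frac{d}{ds}\|a\|_s^2\geq-p\|a\|_s^2$.

Let $I_0=\{1,\dots,p\}$. We claim that $b_{IJ}\geq-p+1$ unless $I=J=I_0$. If $I\neq J$, this holds because $|I\cap J|\leq p-1$. If $I=J\neq I_0$, there are $j\in I_0\setminus I$ and $j'\in I\setminus I_0$, and it holds because $\mu_j-\mu_{j'}\geq0$.

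Now assume $\int a\wedge\kappa_s^{k-p}=0$. The form $\beta\wedge\kappa_s^{k-p}$ is harmonic, of top degree and of integral zero. Since the manifold is connected, it vanishes. Thus $\sum_I\beta_{II}=0$ at every point, and the Cauchy-Schwarz inequality gives $|\beta_{I_0I_0}|^2\leq(\nu-1)\sum_{I\neq I_0}|\beta_{II}|^2$. So the components other than $\beta_{I_0I_0}$ carry at least the fraction $1/\nu$ of $|\beta|^2$. For such $a$ we obtain
\[
\tfrac{d}{ds}\|a\|_s^2\geq(-p+1/\nu)\|a\|_s^2
\]
at our value of $s$.

The plane spanned by the two classes has a $\|\cdot\|_s$-orthonormal basis whose first vector satisfies $\int a\wedge\kappa_s^{k-p}=0$. The number $(\log G)'(s)$ is the sum of the derivatives of the squared norms of these two vectors, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume $\dim H^{p,p}\geq2$. List the eigenvalues with multiplicity, so that $d_p=|\rho_1|\geq|\rho_2|\geq\cdots$. Choose a basis $a_1,a_2$ of an invariant plane on which $f^*$ has determinant $\rho_1\rho_2$. Let $G(s)$ be its Gram determinant, and put $v(s)=\int\kappa_s^k$. The constants below do not depend on $n$ or $s$.

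Fix closed $(p,p)$-forms $\beta_j\in a_j$. As $\kappa_s\geq e^s\omega_n$, we have $|(f^n)^*\beta_j|_{\kappa_s}\leq Ce^{-ps}$. Hadamard's inequality gives
\begin{equation}\label{eq:Gup}
|\rho_1\rho_2|^{2n}G(s)\leq Ce^{-4ps}v(s)^2 .
\end{equation}
Next fix closed $(k-p,k-p)$-forms $\gamma_1,\gamma_2$ with $\int\beta_i\wedge\gamma_j=\delta_{ij}$. As $\kappa_s\geq\omega$, we have $|\gamma_j|_{\kappa_s}\leq C$. Hence $|x_j|^2\leq Cv(s)\|x_1a_1+x_2a_2\|_s^2$ for all $x_1,x_2\in\bC$, and
\begin{equation}\label{eq:Glow}
G(s)\geq C^{-1}v(s)^{-2}.
\end{equation}

Put $s_1=n\log(d_{p-1}/d_p)$ and $s_2=n\log(d_p/d_{p+1})$, so that $s_1<s_2$. For $s\in[s_1,s_2]$, log-concavity gives $e^{js}d_j^n\leq e^{ps}d_p^n$ for all $j$. Expanding $\kappa_s^k$, we get $v(s)\leq C_\epsilon e^{\epsilon n}e^{ps}d_p^n$ for each $\epsilon>0$. Lemma \ref{lmm:gram}, together with \eqref{eq:Gup} at $s_2$ and \eqref{eq:Glow} at $s_1$, now yields
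\[
e^{(s_2-s_1)/\nu}\leq\frac{e^{2ps_2}G(s_2)}{e^{2ps_1}G(s_1)}\leq C_\epsilon e^{4\epsilon n}\frac{d_p^{4n}}{|\rho_1\rho_2|^{2n}} .
\]
Take $2n$-th roots, and let $n\to\infty$ and then $\epsilon\to0$. This gives the stated bound for $|\rho_2|$, which is less than $d_p$.
\end{proof}

Consequently Proposition \ref{prop:DS} applies to every cohomologically hyperbolic automorphism.

\section{Potentials with logarithmic growth}\label{sec:pot}

We return to a meromorphic family $(X,f)$. To solve $dd^c$-equations on $X_t$ with control in $t$, we place all the fibers in one compact manifold.

\subsection{Spreading out}
Choose a finitely generated $\bC$-algebra $\mathcal A\subset K$ over which $X\subset\bP^N$, $f$ and $f^{-1}$ are defined. After inverting one element of $\mathcal A$, we get a smooth affine variety $S=\Spec\mathcal A$, a smooth projective morphism $Y\to S$ with connected fibers, and an automorphism $f$ of $Y$ over $S$. Evaluation at $t$ is a point of $S$, and the fiber of $Y$ over this point is $X_t$.

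Embed $S$ as a closed subvariety of an affine space, and let $\bar S$ be its projective closure. By a \emph{compactification} we mean a projective manifold $\bar Y\supset Y$ such that $D=\bar Y\setminus Y$ is a simple normal crossing divisor and $Y\to S$ extends to a morphism $\bar Y\to\bar S$. We give $\bar Y$ a Fubini-Study form $\kappa$, which restricts to a K\"ahler model form on the $X_t$. Since $Y\to S$ is proper, $D$ is mapped to the hyperplane at infinity. The map $\bar Y\to\bar S$ is Lipschitz and elements of $\mathcal A$ are $O(|t|^{-C})$, so
\begin{equation}\label{eq:dist}
\dist(X_t,D)\geq e^{-C\ell}.
\end{equation}

A form on $Y$ is \emph{tame} if it extends smoothly to some compactification. Any two compactifications are dominated by a third. Hence tame forms make up an algebra, which contains $\omega$ and is stable under $(f^{\pm1})^*$.

\subsection{The $dd^c$-equation}
The next lemma is a variant of the construction of Green forms of logarithmic type by Gillet and Soul\'e \cite{GS}.

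\begin{lmm}\label{lmm:green}
Let $W$ be a projective manifold of dimension $m\geq2$ with a K\"ahler metric, and let $D$ be a simple normal crossing divisor with components $\iota_i:D_i\to W$. Let $\Omega$ be a smooth closed real $(j,j)$-form on $W$, with $j\geq1$, that is exact on $W\setminus D$. Then
\[
\Omega=dd^cU+\sum_i\iota_{i*}\gamma_i ,
\]
where the $\gamma_i$ are smooth closed real $(j-1,j-1)$-forms on $D_i$, and $U$ is a real integrable form, smooth off $D$, with $|U|\leq C(1+\log^+\dist(\cdot,D)^{-1})$.
\end{lmm}

\begin{proof}
By \cite[Corollaire 8.2.8]{De}, the kernel of $H^{2j}(W)\to H^{2j}(W\setminus D)$ is the sum of the images of the Gysin maps $\iota_{i*}$. These maps have type $(1,1)$, so we can choose the $\gamma_i$ such that the current $R=\Omega-\sum\iota_{i*}\gamma_i$ is exact.

Let $\mathsf G$ be the Green operator of the Hodge Laplacian, and let $\mathsf\Lambda$ be the contraction with the K\"ahler form. On closed currents of pure type, the K\"ahler identities show that $dd^c\mathsf\Lambda$ is a non-zero real multiple of the Laplacian. So a constant multiple $U$ of $\mathsf\Lambda\mathsf GR$ solves $dd^cU=R$. It is smooth off $D$ by elliptic regularity. The kernel of $\mathsf G$ is $O(\dist(x,y)^{2-2m})$, whence
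\[
|U(x)|\leq C+C\sum_i\int_{D_i}\dist(x,y)^{2-2m}\,dy .
\]
As $D_i$ has real dimension $2m-2$, this is the required bound.
\end{proof}

Let $P$ be the characteristic polynomial of $f^*$ on $H$. By Poincar\'e duality it is also that of $(f^{-1})^*$.

\begin{prop}\label{prop:pot}
Let $\Omega$ be a tame closed real $(j,j)$-form, with $j\geq1$. There are a K\"ahler model form $\kappa$ and smooth real forms $U_t$ on $X_t$ such that
\[
P(f^*)\Omega=dd^cU_t\ \text{ on }X_t,\qquad|U_t|_\kappa\leq C\ell .
\]
\end{prop}

\begin{proof}
Write $P=\prod_bP^{(b)}$, where $P^{(b)}$ is the characteristic polynomial on $H^b$. The operator $P^{(b)}(f^*)$ kills the local system formed by the groups $H^b$ of the fibers of $Y\to S$. So it kills the corresponding graded piece of the Leray filtration of $H^{2j}(Y,\bR)$. It follows that $P(f^*)=0$ on $H^{2j}(Y,\bR)$. Apply Lemma \ref{lmm:green} to $P(f^*)\Omega$ on a compactification where this form is smooth, restrict to $X_t$, and use \eqref{eq:dist}.
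\end{proof}

We will combine this with an elementary inequality. If $U$ is a real $(j,j)$-form, then $C|U|_\kappa\kappa^j\pm U$ are positive. So if $R,R'$ have the complementary bidegree and $R\pm R'\geq0$, then
\begin{equation}\label{eq:point}
|U\wedge R'|\leq C|U|_\kappa\,\kappa^j\wedge R .
\end{equation}

\subsection{Smoothing the diagonal}
Consider the family $Z=X\times X$, spread out as $Y\times_SY$. Let $\omega_Z$ be its product K\"ahler form and $\Delta$ its diagonal.

\begin{prop}\label{prop:diag}
There are a tame closed real $(k,k)$-form $\Xi$ on $Y\times_SY$ and a constant $C$ with the following property. Let $\Psi$ be a smooth real $(k,k)$-form on $Z_t$, and let $R$ be a smooth closed form with $R\pm dd^c\Psi\geq0$. If $|R|\leq e^{A\ell}$ and $\|\{R\}\|\leq B/\ell$ with $A,B\geq1$, then
\[
\Big|\int_{\Delta_t}\Psi-\int_{Z_t}\Xi\wedge\Psi\Big|\leq CAB .
\]
\end{prop}

\begin{proof}
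Choose a compactification $(\bar Z,\kappa)$ in which the closure $\bar\Delta$ of the diagonal is smooth, and to which the map to $\bP^N\times\bP^N$ extends. Let $\Xi$ be a smooth closed real $(k,k)$-form in the class of $\bar\Delta$. Let $\pi:\tilde Z\to\bar Z$ be the blow-up of $\bar\Delta$, with exceptional divisor $E$ and a K\"ahler form $\tilde\kappa$.

Lemma \ref{lmm:green} gives $\pi^*\Xi=dd^cU+\iota_*\gamma$ with $\gamma$ closed on $E$. The current $\pi_*\iota_*\gamma$ is a constant multiple of $[\bar\Delta]$, and comparing classes shows that the constant is $1$. We deduce
\begin{equation}\label{eq:fiber}
\int_{Z_t}\Xi\wedge\Psi-\int_{\Delta_t}\Psi=\int_{\tilde Z_t}U\wedge\pi^*dd^c\Psi .
\end{equation}
Indeed, extend $\Psi$ smoothly to the total space, and test the identity of currents against products of $\Psi$ with compactly supported forms of top degree on $S$. This proves \eqref{eq:fiber} for almost every fiber. Over $S$, both $\tilde Z$ and $E$ project submersively, so both sides depend continuously on the fiber.

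Let $\varrho(x,y)\leq1$ be the normalized distance between $x$ and $y$ in $\bP^N$. It is Lipschitz on $\bar Z$ and vanishes on $\bar\Delta$. Hence $|U|\leq C(1+|\log\varrho|)$, and by \eqref{eq:point} the right side of \eqref{eq:fiber} has modulus at most
\[
C\int_{\tilde Z_t}(1+|\log\varrho|)\,\tilde\kappa^{k-1}\wedge\pi^*R .
\]
The mass of $\tilde\kappa^{k-1}\wedge\pi^*R$ is computed in cohomology and is at most $CB/\ell$. So the region $\{\varrho\geq\epsilon\}$ contributes at most $C(1+|\log\epsilon|)B/\ell$.

Off the diagonal we have $\tilde\kappa\leq C\dist(\cdot,\bar\Delta)^{-2}\kappa\leq e^{C\ell}\varrho^{-2}\omega_Z$ on $Z_t$. By Lelong's monotonicity formula, the part of $X_t$ in a ball of radius $s$ of $\bP^N$ has volume at most $Cs^{2k}$. So the region $\{\varrho<\epsilon\}$ contributes at most
\[
e^{(A+C)\ell}\int_{\{\varrho<\epsilon\}}(1+|\log\varrho|)\varrho^{2-2k}\omega_Z^{2k}\leq e^{(A+C')\ell}\epsilon .
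\]
Take $\epsilon=e^{-(A+C')\ell}$.
\end{proof}

\section{Hybrid dynamics of cohomologically hyperbolic automorphisms}\label{sec:hybrid}

\subsection{Construction of the measures}
From now on $(X,f)$ is a meromorphic family of cohomologically hyperbolic automorphisms. By Theorem \ref{thm:C} and Proposition \ref{prop:DS}, $d$ is a simple root of $P$, and we can fix $\delta<d$ larger than the moduli of the other roots. Put $\vartheta=\delta/d$. For $n\geq0$ we have $\|(f^{\pm n})^*\|\leq Cd^n$ on $H$, and
\begin{equation}\label{eq:gap}
\|(f^n)^*\|_{H^j}\leq C\delta^n\quad(j\neq2p),\qquad\|(f^{-n})^*\|_{H^j}\leq C\delta^n\quad(j\neq2q).
\end{equation}

The mass $c=\lim d^{-n}\int\omega_n^p\wedge\omega^q$ does not depend on $t$. For integers $m\leq n$, define
\[
\eta_{m,n,t}=c^{-1}d^{m-n}\,\omega_n^p\wedge\omega_m^q\ \text{ on }X_t,\qquad
\eta_{m,n,0}=c^{-1}d^{m-n}\MA(\underbrace{\omega_n,\dots,\omega_n}_{p},\underbrace{\omega_m,\dots,\omega_m}_{q}).
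\]
These measures have uniformly bounded mass. Proposition \ref{prop:DS} gives $\eta_t=\lim_{m\to-\infty}\lim_{n\to\infty}\eta_{m,n,t}$ for $t\neq0$. Here is the precise form of Theorem \ref{thm:A}.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item As $m\to-\infty$ and $n\to\infty$, the measures $\eta_{m,n,0}$ converge weakly to an $f$-invariant Radon probability measure $\eta_0$. Moreover, $\eta_t\to\eta_0$ weakly on $X^{\hyb}$.
\item The measure $\eta_0$ gives no mass to proper algebraic subvarieties of $X$.
\item For model functions $\Phi,\Phi'$ there is $C$ such that, for all $n\geq1$ and all small $t$, including $t=0$,
\[
\Big|\int(\Phi\circ f^n)\,\Phi'\,d\eta_t-\int\Phi\,d\eta_t\int\Phi'\,d\eta_t\Big|\leq Cn\vartheta^{n/2}.
\]
In particular $\eta_0$ is mixing.
\end{enumerate}
\end{thm}

For K3 surfaces, the limit of $\eta_{-n,n,0}$ is Filip's measure, normalized to have mass one; see \cite[\S5.1]{Ir}. So (1) contains the main theorem of \cite{Ir}.

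\subsection{Uniform estimates for archimedean parameters}
We use the $dd^c$-method of Dinh and Sibony, keeping track of $t$ by means of Proposition \ref{prop:pot}. Write $P(x)=\sum_{j=0}^hP_jx^j$.

\begin{lmm}\label{lmm:rec}
Suppose that $|x_n|\leq M$ for $0\leq n<h$, and that $|\sum_jP_jd^jx_{n+j}|\leq M\vartheta^n$ for all $n\geq0$. Then $|x_n|\leq CM$ and $|x_n-x_{n'}|\leq CM\vartheta^n$ for all $n'\geq n\geq0$.
\end{lmm}

\begin{proof}
The vectors $v_n=(x_n,\dots,x_{n+h-1})$ satisfy $v_{n+1}=Tv_n+O(M\vartheta^n)$, where $T$ is the companion matrix of $d^{-h}P(dx)$. It has the simple eigenvalue $1$, and its other eigenvalues have modulus less than $\vartheta$. The component of $v_n$ on the fixed line has increments $O(M\vartheta^n)$. The component in the invariant complement is $O(M\vartheta^n)$.
\end{proof}

The next proposition is the main estimate. Its constant does not depend on the interval $[a,b]$, which will be essential for mixing and for the exponents.

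\begin{prop}\label{prop:key}
There is a constant $C$ with the following property. Let $a\leq b$ be integers, $u$ a smooth real function on $X_t$, and $\Theta$ a smooth closed $(1,1)$-form with
\[
\pm dd^cu\leq\Theta,\qquad\{\Theta\}=\sum_{i=a}^b(f^i)^*c_i,\quad c_i\in H^2 .
\]
Suppose that $\ell\sum\|c_i\|\leq M$, and that $|\int u\,d\eta_{m,n,t}|\leq M$ whenever $a-h<m\leq a$ and $b\leq n<b+h$. Then $|\int u\,d\eta_t|\leq CM$, and for all $m\leq a$ and $n\geq b$,
\[
\Big|\int u\,d\eta_{m,n,t}-\int u\,d\eta_t\Big|\leq CM(\vartheta^{a-m}+\vartheta^{n-b}).
\]
\end{prop}

\begin{proof}
Put $x_{m,n}=\int u\,d\eta_{m,n,t}$, and apply Proposition \ref{prop:pot} to $\omega^p$. By Stokes' formula,
\[
\sum_jP_jd^jx_{m,n+j}=c^{-1}d^{m-n}\int dd^cu\wedge(f^n)^*U_t\wedge\omega_m^q .
\]
By \eqref{eq:point}, this has modulus at most $C\ell d^{m-n}\int\Theta\wedge(f^n)^*\kappa^{p-1}\wedge\omega_m^q$. We compute the last integral in cohomology, pulling its $i$-th term back by $f^{-i}$. By \eqref{eq:gap} it equals
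\[
\sum_ic_i\cdot(f^{n-i})^*\{\kappa^{p-1}\}\cdot(f^{m-i})^*\{\omega^q\}\leq C\sum_i\|c_i\|\,\delta^{n-i}d^{i-m}.
\]
The same argument applies to $f^{-1}$. For $m\leq a$ and $n\geq b$ we obtain
\[
\Big|\sum_jP_jd^jx_{m,n+j}\Big|\leq CM\vartheta^{n-b},\qquad
\Big|\sum_jP_jd^jx_{m-j,n}\Big|\leq CM\vartheta^{a-m}.
\]

Lemma \ref{lmm:rec}, applied in the variable $m$, gives $|x_{m,n}|\leq CM$ for all $m\leq a$ and $b\leq n<b+h$. We can then apply it in the variable $n$, and we get $|x_{m,n}-x_{m,n'}|\leq CM\vartheta^{n-b}$ for all $m\leq a$ and $n'\geq n\geq b$. By symmetry, $|x_{m,n'}-x_{m',n'}|\leq CM\vartheta^{a-m}$ for $m'\leq m$. Let $n'\to\infty$ and then $m'\to-\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\emph{Part (1).} Let $\Phi$ be a model function. By Lemma \ref{lmm:model}, Proposition \ref{prop:key} applies to $u=\Phi$ with $a=b=0$ and with $M$ independent of $t$. Thus
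\[
\Big|\int\Phi\,d\eta_{m,n,t}-\int\Phi\,d\eta_t\Big|\leq C(\vartheta^{-m}+\vartheta^n)\qquad(m\leq0\leq n,\ t\neq0).
\]
By Proposition \ref{prop:MA}, every limit value of $\int\Phi\,d\eta_t$ as $t\to0$ lies within $C(\vartheta^{-m}+\vartheta^n)$ of $\int\Phi\,d\eta_{m,n,0}$. So the limit of the first integral in $t$ and the limit of the second in $(m,n)$ exist and are equal. Density of model functions gives $\eta_0$ and both convergences. Total mass and invariance pass to the limit.

\emph{Part (2).} Let $s$ be a non-zero section of $\mathcal O_X(j)$, with Fubini-Study norm $\|s\|$. For each integer $A\geq1$, consider the model function $\Phi_A=\frac1{2\ell}\log(\|s\|^2+|t|^{2A})$. It equals $\max(\log\|s\|,-A)$ on $X^{\an}$, and $\pm dd^c\Phi_A$ is bounded by a closed form of class $2j\{\omega\}/\ell$. Apply Proposition \ref{prop:key} and let $t\to0$. We get
\[
\Big|\int\Phi_A\,d\eta_0\Big|\leq C\Big(j+\max_{-h<m\leq0\leq n<h}\Big|\int\Phi_A\,d\eta_{m,n,0}\Big|\Big).
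\]
The right side is bounded in $A$, because the measures in it are carried by finitely many divisorial points, where $\|s\|\neq0$. Hence $\log\|s\|$ is $\eta_0$-integrable, and $\{s=0\}$ has measure zero.

\emph{Part (3).} Following \cite{DSm}, we use the automorphism $F=(f,f^{-1})$ of $Z=X\times X$. On $H\otimes H$ it has the simple eigenvalue $d^2$, in degree $2k$. Its other eigenvalues have modulus less than $d\delta=\vartheta d^2$. So Lemma \ref{lmm:rec} also holds for its characteristic polynomial $Q=\sum Q_ix^i$, with $d^2$ in place of $d$.

Let $t\neq0$ and put $w(x,y)=\Phi(x)\Phi'(y)$. By Lemma \ref{lmm:model} and the Cauchy-Schwarz inequality, $\pm dd^cw\leq\Theta$, where $\Theta=C(\mathrm{pr}_1^*\Theta_\Phi+\mathrm{pr}_2^*\Theta_{\Phi'})$. For $n,j\geq0$, put $\Omega_j=c^{-1}d^{-2j}\,\mathrm{pr}_1^*\omega_j^p\wedge\mathrm{pr}_2^*\omega_{-j}^q$ and
\begin{gather*}
I_n=\int(\Phi\circ f^n)(\Phi'\circ f^{-n})\,d\eta_t,\\
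J_{n,j}=d^{-2n}\int_{\Delta_t}(F^n)^*(w\Omega_j),\qquad
J'_{n,j}=d^{-2n}\int_{Z_t}\Xi\wedge(F^n)^*(w\Omega_j).
\end{gather*}
The number $J_{n,j}$ is the integral of $(\Phi\circ f^n)(\Phi'\circ f^{-n})$ against $\eta_{-n-j,n+j,t}$. Proposition \ref{prop:key} applies to this function with $a=-n$, $b=n$ and bounded $M$. Hence
\begin{equation}\label{eq:mix1}
|I_n-J_{n,j}|\leq C\vartheta^j .
\end{equation}

The closed form $R=(F^n)^*(\Theta\wedge\Omega_j)$ satisfies $R\pm dd^c(F^n)^*(w\Omega_j)\geq0$ and $|R|\leq e^{C(n+j+1)\ell}$. It has degree $2k+2$, so $\|\{R\}\|\leq C(d\delta)^n/\ell$. Proposition \ref{prop:diag} gives
\begin{equation}\label{eq:mix2}
|J_{n,j}-J'_{n,j}|\leq C(n+j+1)\vartheta^n .
\end{equation}

By Proposition \ref{prop:pot} for $F^{-1}$, we have $Q(F_*)\Xi=dd^cU_t$ with $|U_t|_\kappa\leq C\ell$. Stokes' formula and \eqref{eq:point} give
\[
\Big|\sum_iQ_id^{2i}J'_{n+i,j}\Big|\leq C\ell d^{-2n}\int_{Z_t}\kappa^{k-1}\wedge R\leq C\vartheta^n .
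\]
The $J_{n,j}$ are bounded, so \eqref{eq:mix2} gives $|J'_{n,j}|\leq C(j+1)$ for $n<\deg Q$. By Lemma \ref{lmm:rec},
\begin{equation}\label{eq:mix3}
|J'_{n,j}-J'_{n',j}|\leq C(j+1)\vartheta^n\qquad(n'\geq n).
\end{equation}

Take $j=n$. Then \eqref{eq:mix1}--\eqref{eq:mix3} show that $\limsup_{n'\to\infty}|I_n-I_{n'}|\leq C(n+1)\vartheta^n$. Since $\eta_t$ is mixing, $I_{n'}\to\int\Phi\,d\eta_t\int\Phi'\,d\eta_t$. This proves the estimate at even times. For odd times, replace $\Phi$ by $\Phi\circ f$. The case $t=0$ follows from (1). Finally, model functions span a dense subspace of $L^2(\eta_0)$, so $\eta_0$ is mixing. \qed

\section{Degeneration of Lyapunov exponents}\label{sec:lyap}

\subsection{The non-archimedean exponents}
Let $z_a$ be the coordinates of $\bP^N$. At a point of $X^{\an}$, we give the tangent space over the completed residue field the norm
\[
|v|=\max_{a,b}|(z_a\,dz_b-z_b\,dz_a)(v)|\big/\max_a|z_a|^2 .
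\]
By Lemma \ref{lmm:model},
\[
\Phi_{j,n}=\frac1{2\ell}\log\frac{\omega_n^j\wedge\omega^{k-j}}{\omega^k}
\]
is a model function. On $X^{\an}$ it equals $\log\|\wedge^jDf^n\|$. This follows from \eqref{eq:FS}, because the wedge product is a perfect pairing between complementary exterior powers of the unit ball of the cotangent space. On $X_t$, let $\sigma_1\geq\dots\geq\sigma_k$ denote singular values. The quotient above is $\binom kj^{-1}$ times the $j$-th elementary symmetric function of the $\sigma_i(Df^n)^2$. So $\Phi_{j,n}=\ell^{-1}\log\|\wedge^jDf^n\|+O(1/\ell)$ on $X_t$.

The exponents of $\eta_0$ are defined by
\[
\lambda_1+\dots+\lambda_j=\lim_{n\to\infty}\frac1n\int\log\|\wedge^jDf^n\|\,d\eta_0 .
\]
Since $\eta_0$ is ergodic, Kingman's theorem shows that $\Phi_{j,n}/n$ converges to this constant in $L^1(\eta_0)$. Theorem \ref{thm:main} then gives
\begin{equation}\label{eq:sing}
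\lim_{n\to\infty}\lim_{t\to0}\int\Big|\frac{\log\sigma_j(Df^n)}{n\ell}-\lambda_j\Big|\,d\eta_t=0 .
\end{equation}
Thus $\lambda_1\geq\dots\geq\lambda_k$, and the exponents of $f^{-1}$ are the $-\lambda_j$.

As $\log|\det Df^n|$ is an additive cocycle, \eqref{eq:sing} also gives $\ell^{-1}\sum_{j\leq k}\chi_j(t)\to\sum_{j\leq k}\lambda_j$. So the two assertions in \eqref{eq:lyap} are equivalent, and they hold for $f$ if and only if they hold for $f^{-1}$. Put
\[
\chi(t)=\sum_{j\leq p}\chi_j(t),\qquad\Lambda=\sum_{j\leq p}\lambda_j,\qquad L_n(t)=\int\log\|\wedge^pDf^n\|\,d\eta_t .
\]
Subadditivity gives $\chi(t)\leq L_n(t)/n$. By \eqref{eq:sing},
\begin{equation}\label{eq:upper}
\limsup_{t\to0}\chi(t)/\ell\leq\Lambda .
\end{equation}

\subsection{Estimation along the unstable bundle}
For $t\neq0$, let $E^u$ be the Oseledets unstable bundle of $\eta_t$. It has rank $p$, and
\begin{equation}\label{eq:det}
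\int\log|\det(Df^n|_{E^u})|\,d\eta_t=n\chi(t).
\end{equation}
Vectors of $E^u$ are expanded eventually, but they might first be contracted for a long time. We measure this by
\[
g_n=\log^+\|(Df^n|_{E^u})^{-1}\| .
\]
Buzzi, Crovisier and Sarig \cite{BCS} showed for smooth surface diffeomorphisms that such episodes cost entropy. The next proposition is a pluripotential estimate in the same spirit.

\begin{prop}\label{prop:unstable}
For all $n\geq1$ and all small $t\neq0$, we have $\int g_n\,d\eta_t\leq C\ell$.
\end{prop}

\begin{proof}
For $m<0$, put
\[
V=\omega_n^p\wedge\omega_m^q,\qquad V'=\omega_n^{p-1}\wedge\omega\wedge\omega_m^q,\qquad u_m=\log\frac{V+V'}{V}\geq0 .
\]
We check the hypotheses of Proposition \ref{prop:key} for $u_m$, with $a=m$, $b=n$ and $M=C\ell$.

Identify volume forms with their densities in local holomorphic coordinates. Let $\varphi_i$ be the local potential $\log\|\tau\|$ of $\omega_i$. By \eqref{eq:FS}, the density of $\omega_{i_1}\wedge\dots\wedge\omega_{i_k}$ is $\exp(-4\sum_j\varphi_{i_j})$ times a sum of squared moduli of holomorphic functions. So $\log V$ and $\log V'$ become plurisubharmonic after adding $4k(\varphi_m+\varphi_0+\varphi_n)$. The same is then true of $\log(V+V')$. Hence $dd^cu_m$ is the difference of two smooth closed positive forms, each of class
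\[
2c_1(K_{X_t})+4k\{\omega_m+\omega+\omega_n\}.
\]
We take $\Theta$ to be their sum, so that $\sum\|c_i\|\leq C$.

Now let $m-h<m'\leq m$ and $n\leq n'<n+h$, and put $V''=\omega_{n'}^p\wedge\omega_{m'}^q$. Lemma \ref{lmm:model} gives $V''\leq e^{C\ell}V$. Therefore $u_m\leq\log(1+e^{C\ell}V'/V'')\leq C\ell+V'/V''$, and
\[
\int u_m\,d\eta_{m',n',t}\leq C\ell+Cd^{m-n}\int V'\leq C\ell ,
\]
because $\int V'\leq C\delta^nd^{-m}$. Proposition \ref{prop:key} now gives $\int u_m\,d\eta_t\leq C\ell$, uniformly in $m$ and $n$.

Let $m\to-\infty$. At $\eta_t$-almost every point, the multiplicative ergodic theorem \cite[\S1]{Ru} shows that $\sigma_{q+1}(Df^m)/\sigma_q(Df^m)\to0$, and that the span of the $p$ least expanded singular directions of $Df^m$ converges to $E^u$. So $\omega_m^q$, after normalization, converges to the pull-back of the volume form of $TX_t/E^u$. It follows that
\[
\frac{V'}{V}\longrightarrow\frac{(\omega_n^{p-1}\wedge\omega)|_{E^u}}{\omega_n^p|_{E^u}}=\frac1p\sum_{j=1}^p\sigma_j(Df^n|_{E^u})^{-2}.
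\]
Thus $2g_n\leq\log p+\lim u_m$, and Fatou's lemma finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
By the min-max principle, $\sigma_p(Df^n)\geq e^{-g_n}$. Proposition \ref{prop:unstable} and \eqref{eq:sing} give $\lambda_p\geq0$. The same argument for $f^{-1}$ gives $\lambda_{p+1}\leq0$. In view of \eqref{eq:upper}, it remains to show that $\liminf_{t\to0}\chi(t)/\ell\geq\Lambda$ in the three cases. We need some linear algebra.

\begin{lmm}\label{lmm:lin}
Let $A$ and $B$ be composable isomorphisms of $k$-dimensional Hermitian spaces. Let $E$ be a $p$-dimensional subspace of the source of $A$, and put $\epsilon=\sigma_{p+1}(A)\|(A|_E)^{-1}\|$. Then, with $C$ depending only on $k$,
\[
\|\wedge^p(BA)\|\leq\|\wedge^pA\|\,\big(|\det(B|_{AE})|+C\epsilon\|\wedge^pB\|\big).
\]
\end{lmm}

\begin{proof}
We may assume $\epsilon<1/2$. Let $G$ be the image under $A$ of the span of its first $p$ singular directions. For $v\in E$, the component of $Av$ orthogonal to $G$ has norm at most $\sigma_{p+1}(A)|v|\leq\epsilon|Av|$. So $G$ and $AE$ are represented by unit $p$-vectors $\gamma$ and $\xi$ with $|\gamma-\xi|\leq C\epsilon$.

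The ratio of the second singular value of $\wedge^pA$ to the first is $\sigma_{p+1}(A)/\sigma_p(A)\leq\epsilon$. Hence $\wedge^pA/\|\wedge^pA\|$ maps each unit vector to within $\epsilon$ of some $z\gamma$ with $|z|\leq1$, and so to within $C\epsilon$ of $z\xi$. Now apply $\wedge^pB$.
\end{proof}

\emph{Cases (1) and (3).} Suppose first that $\lambda_{p+1}<0$. By Lemma \ref{lmm:model} there is $C_0$ such that $\|\wedge^pDf^n\|\leq e^{C_0n\ell}|\det(Df^n|_E)|$ for every tangent $p$-plane $E$. Fix a positive integer $j$ with $C_0+j\lambda_{p+1}\leq0$. Apply Lemma \ref{lmm:lin} to
\[
A=Df^{jn}_x,\qquad B=Df^n_{f^{jn}(x)},\qquad E=E^u(x).
\]
Take logarithms and integrate. By invariance and \eqref{eq:det},
\[
L_{(j+1)n}(t)-L_{jn}(t)\leq n\chi(t)+C+\int g_{jn}\,d\eta_t+\int\big(C_0n\ell+\log\sigma_{p+1}(Df^{jn})\big)^+d\eta_t .
\]
Divide by $n\ell$, and let $t\to0$ and then $n\to\infty$. The left side tends to $\Lambda$. The first integral contributes nothing by Proposition \ref{prop:unstable}. The second contributes nothing by \eqref{eq:sing} and the choice of $j$. This gives the lower bound.

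If $\lambda_1=0$, then $\Lambda=0$, and the lower bound holds because $\chi(t)>0$. Passing to $f^{-1}$, we also obtain \eqref{eq:lyap} when $\lambda_p>0$ or $\lambda_k=0$. The only remaining possibility is $\lambda_1>0=\lambda_p=\lambda_{p+1}>\lambda_k$, which proves case (3). This possibility forces $2\leq p\leq k-2$, which proves case (1).

\emph{Case (2).} Here the lower bound follows from \eqref{eq:sing} and the following more precise estimate.

\begin{prop}
Suppose that $\varpi\in H^0(X,\Omega^2_{X/K})$ is non-degenerate and that $f^*\varpi=\zeta\varpi$ with $\zeta\in K$. Then, for all $n\geq1$ and all small $t\neq0$,
\[
0\leq\frac{L_n(t)}n-\chi(t)\leq\frac{C\ell}{\sqrt n}.
\]
\end{prop}

\begin{proof}
Comparing total volumes gives $|\zeta(t)|=1$. Vectors of $E^u$ are contracted by backward iteration, so $E^u$ is isotropic. The stable bundle is isotropic for a similar reason, so both are Lagrangian.

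As in the proof of Lemma \ref{lmm:model}(1), the functions $\frac1{2\ell}\log(1+|\varpi|^2)$ and $\frac1\ell\log|\varpi^{k/2}|$ are model functions, hence bounded. By Cramer's rule, $\varpi$ and its inverse have norm at most $e^{C\ell}$. The form $\varpi$ identifies $TX_t/E^u$ with the dual of $E^u$. So the map induced by $Df^n$ on $TX_t/E^u$ has norm at most $e^{C\ell+g_n}$.

In the splitting $E^u\oplus(E^u)^\perp$, write
\[
Df^n=\begin{pmatrix}A_n&B_n\\0&D_n\end{pmatrix}=\begin{pmatrix}A_n&0\\0&D_n\end{pmatrix}\begin{pmatrix}1&A_n^{-1}B_n\\0&1\end{pmatrix}.
\]
We have $\|A_n^{-1}\|\leq e^{g_n}$ and $\|D_n\|\leq e^{C\ell+g_n}$. Put $g_0=0$ and $g_n^*=\max_{j\leq n}g_j$. The chain rule gives
\[
A_n^{-1}B_n=\sum_{j=0}^{n-1}A_{j+1}^{-1}(B_1\circ f^j)D_j,\qquad\text{so}\qquad\|A_n^{-1}B_n\|\leq ne^{C\ell+2g_n^*}.
\]
The $p$-th exterior power of the block diagonal factor has norm at most $|\det A_n|\max(1,\|A_n^{-1}\|\|D_n\|)^p$. Therefore
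\begin{equation}\label{eq:sympl}
\log\|\wedge^pDf^n\|\leq\log|\det A_n|+C(\ell+\log n+g_n^*).
\end{equation}

Let $s=\lceil\sqrt n\rceil$. Since $g_{i+j}\leq g_i+Cj\ell$, we have $g_n^*\leq Cs\ell+\sum_{i\leq n/s}g_{is}$. Proposition \ref{prop:unstable} gives $\int g_n^*\,d\eta_t\leq C\ell\sqrt n$. Integrate \eqref{eq:sympl} and use \eqref{eq:det}.
\end{proof}

This completes the proof of Theorem \ref{thm:B}.

\end{document}
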